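\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,times,enumitem}
\usepackage[letterpaper,margin=1.05in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\setlist{noitemsep,topsep=2pt}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\aone}{{\mathbb A}^1}
\newcommand{\pone}{{\mathbb P}^1}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\sA}{{\mathscr A}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Mat}{\operatorname{Mat}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmintro}{Theorem}
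\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{hyp}[thm]{Hypothesis}
\theoremstyle{remark}
\newtheorem{remintro}[thmintro]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{{\bf Rational $\aone$-homotopy theory and set-theoretic\\ complete intersections of codimension two}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Over an algebraically closed field, we show that every local complete intersection of codimension two in affine space is the common zero locus of two polynomials. This answers a question of Murthy in codimension two, in all dimensions and all characteristics. More generally, an irreducible local complete intersection of codimension two in a smooth affine variety is cut out by two equations if and only if its Chow class is torsion. We construct the equations from the rational $\aone$-homotopy types of $SL_2$ and $\pone$, by means of an approximation theorem for matrices of power series.
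\end{abstract}

\begin{footnotesize}
\setcounter{tocdepth}{2}
\tableofcontents
\end{footnotesize}

\section{Introduction}
This paper applies rationalization in unstable $\aone$-homotopy theory to the problem of counting the equations needed to define an affine variety. A closed subscheme of codimension $c$ in an affine variety is a \emph{set-theoretic complete intersection} if its support is the common zero locus of $c$ regular functions. Murthy asked whether every local complete intersection in $\A^n$ has this property \cite[p.~206]{Murthy}. We answer his question when $c=2$.

\begin{thmintro}[See Corollary~\ref{cor:murthy}]
\label{thmintro:murthy}
Suppose $k$ is an algebraically closed field. Every local complete intersection of pure codimension $2$ in $\A^n_k$ is, as a set, the common zero locus of two polynomials.
\end{thmintro}

\begin{remintro}
The case $n=3$ is due to Ferrand and Szpiro \cite{Ferrand,Szpiro}, and Mohan Kumar treated curves of any codimension \cite{MohanKumar}. The case $n=4$ was established over $\overline{\mathbb F}_p$ by Bloch, Murthy and Szpiro \cite{BMS}; see \cite{Das,MandalZinna} for later work on curves and surfaces. Ferrand's method doubles $Z$ along a surjection from its conormal bundle to its canonical bundle. Such a surjection can exist only if $2c_1(Z)^2=0$, and conditions on $c_1^2$ also appear in the results of B\u{a}nic\u{a} and Forster on Stein manifolds \cite{BF}. Theorem~\ref{thmintro:murthy} involves no condition on the dimension or on Chern classes.
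\end{remintro}

In a general smooth affine variety $X$ there is an obstruction. A pair of equations for $Z$ is a morphism $X\setminus Z\to\A^2\setminus 0$, and its existence forces a positive cycle with support $Z$ to vanish in $CH^2(X)$. Asok, Fasel and Hopkins proved that $\A^2\setminus0$ is rationally the motivic Eilenberg--Mac Lane space $K(\Z(2),3)$ \cite{AFH}. Since multiplicities are irrelevant to a set-theoretic problem, one may hope that there are no other obstructions. This is indeed the case.

\begin{thmintro}[See Theorem~\ref{thm:global}]
\label{thmintro:global}
Suppose $X$ is a smooth affine variety over an algebraically closed field, and $Z\subset X$ is a local complete intersection of pure codimension $2$. If $[Z]\in CH^2(X)$ is torsion, then $Z$ is a set-theoretic complete intersection. If $Z$ is irreducible, the converse holds as well.
\end{thmintro}

Homotopy theory does not prove this directly. The scheme $X\setminus Z$ is not affine, so affine representability \cite{AHW} does not turn homotopy classes on it into morphisms. The difficulty is concentrated along $Z$. Indeed, Boraty\'nski showed that a smooth subvariety of affine space is a set-theoretic complete intersection if and only if the zero section of its normal bundle is one \cite{Bor86}. Most of our work goes into the following result.

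\begin{thmintro}[See Theorem~\ref{thm:local}]
\label{thmintro:local}
Suppose $N$ is a rank $2$ vector bundle on a smooth affine variety over an algebraically closed field. If $c_2(N)$ is torsion, then there are two regular functions on $N$ whose common zero locus agrees with the zero section in a neighborhood of the latter.
\end{thmintro}

To prove Theorem~\ref{thmintro:local}, we choose a general homogeneous form $x$ on $N$. It cuts the complement of the zero section into two affine pieces, the hypersurface $B=\{x=0\}$ and its complement. Rational $\aone$-homotopy theory provides a sequence of $SL_2$-valued functions on the complement. Their residue classes along $B$ grow, but they all belong to one family of finite type, so their poles stay bounded. We clear denominators and add terms vanishing to high order on the zero section, so that the matrices have rank exactly one along $B$. After multiplication by a further power of $x$, the first column of such a matrix vanishes along $B$ in a standard way. A version of Ferrand's doubling then removes these zeros. The correction needed in this last step is regular because the residue class is large compared with the poles.

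\begin{remintro}
We do not settle Murthy's question in codimension at least $3$, where $B$ is no longer affine. Our results do cover smooth subvarieties of any codimension whose normal bundle splits suitably (see Corollary~\ref{cor:split}). We make no attempt to bound the degrees of the equations.
\end{remintro}

Section~\ref{s:homotopy} contains the input from homotopy theory, Section~\ref{s:approximation} proves the approximation theorem, and Section~\ref{s:applications} combines the two. Each section begins with a summary of its contents.

\subsubsection*{Preliminaries/Notation}
Throughout, $k$ is an algebraically closed field, and smooth schemes are separated and of finite type over $k$. We write $[-,-]_{\aone}$ for maps in the $\aone$-homotopy category and $H^{p,q}$ for motivic cohomology. The first column map $SL_2\to\A^2\setminus0$ is an $\aone$-weak equivalence. Homotopy classes of self-maps of this space are classified by their degree in $GW(k)=\Z$ \cite{Morel}. In particular, $(a,b)\mapsto(a^m,b^n)$ is homotopic to the $mn$-th power map of $SL_2$. We write $e_1,e_2$ for the standard column vectors, $E_{ij}$ for the matrix units, and $U(c)=1+cE_{12}$.

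\section{Rationalization and maps to $SL_2$}
\label{s:homotopy}
In Section~\ref{ss:rational} we draw two consequences from the results of \cite{AFH}. Section~\ref{ss:bounded} constructs parameter spaces of finite type on which a given cycle class becomes torsion; all our uniform estimates come from these spaces. Section~\ref{ss:paths} puts polynomial homotopies in $SL_2$ into a form suited to approximation.

\subsection{Two consequences of rationalization}
\label{ss:rational}
We use the following known results.

\begin{thm}
\label{thm:known}
Suppose $Y$ is a smooth affine scheme.
\begin{enumerate}
\item The sets $[Y,SL_2]_{\aone}$ and $[Y,\pone]_{\aone}$ are the sets of morphisms modulo naive $\aone$-homotopy, and $[Y,BSL_2]_{\aone}$ is the set of isomorphism classes of $SL_2$-torsors on $Y$ \textup{\cite[\S 4]{AHW}}.
\item The space $\pone$ is $\aone$-nilpotent. On $\aone$-nilpotent spaces, the rationalization functor $\mathrm L_\Q$ rationalizes the $\aone$-homotopy sheaves, and rational equivalences are the maps inducing isomorphisms on rationalized homotopy sheaves \textup{\cite[Theorems 3.4.8 and 4.3.9, Corollary 4.3.10]{AFH}}.
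\item The fundamental class $SL_2\to K(\Z(2),3)$ is a rational equivalence, and $\mathrm L_\Q\pone$ is the homotopy fiber of the squaring map $K(\Q(1),2)\to K(\Q(2),4)$ \textup{\cite[Theorems 5.3.3 and 5.3.11]{AFH}}.
\end{enumerate}
\end{thm}

For a smooth scheme $Y$, not necessarily affine, set $\Gamma(Y):=[Y,SL_2]_{\aone}$. Looping $c_2:BSL_2\to K(\Z(2),4)$ gives the fundamental class up to sign, and hence a homomorphism
\[
\cl:\Gamma(Y)\longrightarrow H^{3,2}(Y,\Q).
\]

\begin{prop}
\label{prop:gamma}
Suppose $Y$ is a smooth scheme.
\begin{enumerate}
\item Every element of $H^{3,2}(Y,\Q)$ has a positive multiple in the image of $\cl$.
\item If $\cl(g)=\cl(g_1)+\cl(g_2)$, then $g^m=g_1^mg_2^m$ in $\Gamma(Y)$ for all sufficiently divisible $m$.
\end{enumerate}
\end{prop}

\begin{proof}
The group $\Gamma(Y)$ is the fundamental group of the space of maps from $Y$ to $BSL_2$, based at the trivial map. The spaces $BSL_2$ and $K(\Q(2),4)$ are $\aone$-simply connected, so their Postnikov towers consist of principal fibrations. By Theorem~\ref{thm:known}, $c_2$ rationalizes each homotopy sheaf. Nisnevich cohomology of $Y$ commutes with $\otimes\Q$ and vanishes above $\dim Y$. Induction on the towers, using exactness of localization of nilpotent groups \cite[Chapter I]{HMR}, shows that $\Gamma(Y)$ is nilpotent and that $\cl$ is its rationalization. This proves (1) and shows that $\ker(\cl)$ is torsion.

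For (2), the subgroup generated by $g,g_1,g_2$ is finitely generated and nilpotent, with torsion commutator subgroup. Its commutator subgroup is thus finite, so its center has some finite index $n$. The $n$-th power map is the transfer homomorphism to the center. Since $g^{-1}g_1g_2$ is torsion, the assertion follows.
\end{proof}

\begin{prop}
\label{prop:twosections}
Suppose $\Theta$ is a line bundle on a smooth affine scheme $Y$. If $c_1(\Theta)^2$ is torsion, then some positive power of $\Theta$ is generated by two sections.
\end{prop}

\begin{proof}
Let $\mathscr T$ be the homotopy colimit of the sequence $\pone\to\pone\to\cdots$ whose $n$-th map is $[a:b]\mapsto[a^n:b^n]$. This map is compatible with the fiber sequence $\A^2\setminus0\to\pone\to B{\mathbf G}_m$. It multiplies the homotopy sheaves of the fiber by $n^2$ and that of the base by $n$. Thus all the transition maps are rational equivalences, and the homotopy sheaves of $\mathscr T$ are the rationalizations of those of $\pone$. It follows that $\mathscr T\simeq\mathrm L_\Q\pone$.

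By Theorem~\ref{thm:known}(3), $c_1(\Theta)$ lifts to a map $Y\to\mathscr T$. Smooth schemes are compact, so this map factors through a finite stage, where it is represented by a morphism $f:Y\to\pone$. Then $f^*\OO(1)$ agrees with a positive power of $\Theta$ up to torsion. Composing $f$ with a further power map removes the torsion.
\end{proof}

\subsection{Killing a cycle class in a bounded family}
\label{ss:bounded}
Fix an integer $d\geq1$. Let $J_r$ be the smooth affine variety of idempotent matrices of size $r+d$ and rank $r$. Every rank $r$ vector bundle on an affine variety of dimension $\leq d$ is pulled back from the tautological bundle on $J_r$. We use this fact, and the splitting and cancellation theorems of Serre and Bass \cite[Chapter IV]{Bass}, without further comment.

\begin{lem}
\label{lem:bounded}
Suppose $Y_0$ is a smooth affine scheme and $\kappa\in CH^2(Y_0)$. There is a smooth morphism $Y\to Y_0$, with $Y$ affine, such that
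\begin{enumerate}
\item the pullback of $\kappa$ to $Y$ is torsion; and
\item if $Z$ is smooth affine of dimension $\leq d$, then every morphism $f:Z\to Y_0$ with $f^*\kappa=0$ lifts to $Y$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $F^\bullet$ denote the filtration of $K_0$ by codimension of support. For smooth affine schemes, $F^2$ is the kernel of rank and determinant, and $c_2$ identifies $F^2/F^3$ with $CH^2$ \cite[Example 15.3.6]{Fulton}. The Adams operation $\psi^2$ acts on $F^i/F^{i+1}$ by $2^i$ \cite{GS}. Put $\vartheta=\psi^2-4$ and $m=\prod_{i=3}^d(2^i-4)$. If $\dim Z\leq d$, then $\prod_{i=3}^d(\psi^2-2^i)$ kills $F^3K_0(Z)$, and therefore $mF^3K_0(Z)\subset\vartheta F^3K_0(Z)$.

Choose $y\in F^2K_0(Y_0)$ with $c_2(y)=\kappa$, and let $V$ be the tautological bundle on $J_d$. On $Y_0\times J_d$ write
\[
my-\vartheta([V]-d)=[P]-[Q],
\]
where $P$ and $Q$ are vector bundles of the same rank $>d$. Let $Y$ be the scheme of isomorphisms $P\to Q$. Since $ch_2\circ\vartheta=0$, the class $ch_2(y)=-\kappa$ vanishes rationally on $Y$. This proves (1).

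In the situation of (2), $f^*y\in F^3K_0(Z)$. Hence $mf^*y=\vartheta([V']-d)$ for a rank $d$ bundle $V'$ on $Z$. Along the corresponding map $Z\to Y_0\times J_d$, the bundles $P$ and $Q$ become stably isomorphic, and so isomorphic.
\end{proof}

\subsection{Polynomial homotopies in $SL_2$}
\label{ss:paths}
A \emph{path} over a $k$-algebra $R$ is an element $W\in SL_2(R[s])$ with $W(0)=1$. We call it \emph{induced} if it is the image of a path over a polynomial ring. In other words, $W=\sigma(v,s)$ for some path $\sigma$ over $k[v_1,\ldots,v_r]$ and some $v\in R^r$.

Paths in $SL_2$ need not be products of elementary matrices, and the next lemma serves as a substitute. Its proof follows the methods of Quillen and Lindel \cite{Quillen,Lindel}.

\begin{lem}
\label{lem:induced}
If $R$ is a smooth $k$-algebra, then every path $W$ over $R$ is induced.
\end{lem}

\begin{proof}
We may assume $R$ is a domain. We first show that $W$ is induced near any given closed point. If $K$ is the fraction field of $R$, then $SL_2(K[s])$ is generated by elementary matrices. Replacing their coefficients by variables and dividing by the value at $s=0$, we obtain $W=\sigma(v,s)$ with $v\in R[1/f]^r$ for some $f\neq0$. For $n\gg0$ and variables $w=(w_1,\ldots,w_r)$, the matrix $\sigma(v+f^nw,s)$ has entries in $R[w,s]$.

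We may assume that $f$ vanishes at the given point and defines a reduced divisor. Apply Gabber's presentation lemma \cite[Theorem 3.1.1]{CHK}. After shrinking $\Spec R$ around the point and changing $f$ by a unit, there is an \'etale map $R_0=k[z_1,\ldots,z_l][1/g]\to R$ with $f\in R_0$ and $R_0/f\cong R/f$. Write $v=v_0+f^nw_0$ with $v_0\in R_0[1/f]^r$ and $w_0\in R^r$. The coefficients of $\sigma(v_0+f^nw,s)$ lie in $R_0[1/f]\cap R=R_0$. For $n'\gg0$, the matrix $\sigma(v_0+f^nw,g^{n'}w's)$ is therefore a path over $k[z,w,w']$. It specializes to $W$ at $w=w_0$, $w'=g^{-n'}$.

Now let $I$ be the set of $a\in R$ for which $W(s'+as)W(s')^{-1}$ is an induced path over $R[s']$. Induced paths are closed under products and under rescaling of $s$. Moreover, $\sigma(v(s),s)$ is induced for any vector $v(s)$ of polynomials in $s$, since its coefficients can be taken as parameters. It follows that $I$ is an ideal.

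Suppose $W=\sigma(v/a^j,s)$ with $v\in R^r$ and $a\neq0$. For $n\gg0$, the expression
\[
\sigma(v/a^j,s'+a^ns)\,\sigma(v/a^j,s')^{-1}
\]
is a polynomial in the symbols $v,a,s',s$. Thus $a^n\in I$. By the local statement, $I=R$, and we conclude by setting $s'=0$.
\end{proof}

The following lemma is an application of Nagata's change of variables.

\begin{lem}
\label{lem:nagata}
Suppose $\sigma$ is a path over $k[v]=k[v_1,\ldots,v_r]$. There exist $Q\in SL_2(k[v,s,T])$ and $h\in T^{-1}k[v,T^{-1}]$ such that
\[
Q|_{T=0}=\sigma,\qquad Q|_{s=0}=1,\qquad Q\cdot(he_1+e_2)\in e_2+T^{-1}k[v,s,T^{-1}]^2.
\]
\end{lem}

\begin{proof}
Put $P=\sigma(v_1+T^b,\ldots,v_r+T^{b^r},s+T^{b^{r+1}})$ with $b\gg0$. As a polynomial in $T$, each non-zero entry of $P$ has leading coefficient in $k^\times$. If $\deg_TP_{12}\geq\deg_TP_{22}$, replace $P$ by $(1+TE_{21})P$. Now $P|_{T=0}=\sigma$, the entry $P_{22}$ has leading coefficient in $k^\times$, and $\deg_TP_{12}<\deg_TP_{22}$.

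Set $P^0=P|_{s=0}$ and $Q=P(P^0)^{-1}$. The series $h_\infty=P^0_{12}/P^0_{22}$ lies in $T^{-1}k[v][[T^{-1}]]$, and
\[
Q\cdot(h_\infty e_1+e_2)=Pe_2/P^0_{22}\equiv e_2 \pmod{T^{-1}}.
\]
Take for $h$ a truncation of $h_\infty$ of order greater than $\deg_TQ$.
\end{proof}

\section{Approximation of matrices of power series}
\label{s:approximation}
This section is purely algebraic. We study $2\times2$ matrices over $A[[x]]$, where $A$ is a graded ring, whose determinant is a power of $x$ and whose constant term has rank exactly one. In Section~\ref{ss:sequences} we introduce notation for keeping track of poles. Section~\ref{ss:admissible} defines admissible matrices and attaches to each a pair of equations. Section~\ref{ss:step} shows that admissibility survives multiplication by a null-homotopic matrix, up to a power of $x$ and a small error (see Theorem~\ref{thm:approximation}).

\subsection{Sequences with controlled poles}
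\label{ss:sequences}
Let $A=\bigoplus_{j\in\Z}A_j$ be a graded $k$-algebra that is a domain. For $f\in A$, write $\ord f$ for the least degree of a non-zero homogeneous component of $f$, with $\ord 0=\infty$. The letter $\nu$ will run through the factorials $1!,2!,3!,\ldots$, so that any fixed integer divides $\nu$ for large $\nu$. We identify two sequences indexed by $\nu$ if they agree for large $\nu$. Put $D=\nu^9$. The following hypothesis is in force throughout this section.

\begin{hyp}
\label{hyp:pair}
We are given sequences $t,\eps,t^*,\eps^*$ of non-zero elements of $A$ such that
\[
tt^*+\eps\eps^*=1,\qquad \ord t,\ \ord\eps\geq D-O(1),\qquad \ord t^*,\ \ord\eps^*\geq-D-O(1).
\]
\end{hyp}

For an integer $i\geq0$ and a function $m=m(\nu)$, define
\[
\sA_i(m)=\bigl\{\text{sequences $f$ in $A$ with } \ord f\geq D\cdot(m-O(\nu^i))\bigr\},\qquad \sA_i=\sA_i(0).
\]
The implied constant may depend on $f$. Then $\sA_i$ is a ring and $\sA_i(m)\sA_i(m')\subset\sA_i(m+m')$. The module $\sA_i(m)$ grows with $i$ and shrinks as $m$ grows.

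Suppose $m$ is a sequence of integers with $0\leq m=O(\nu^9)$. Then $t^m,\eps^m\in\sA_0(m)$ and $(t^*)^m,(\eps^*)^m\in\sA_0(-m)$. Expanding $(tt^*+\eps\eps^*)^{2m}$ shows that $\sA_i(m)$ and $\sA_i(-m)$ are mutually inverse invertible $\sA_i$-modules. We treat their elements as sections of line bundles on $\Spec\sA_i$. Thus $f\in\sA_i(m)$ and $g\in\sA_i(m')$ are \emph{coprime} if $1\in f\sA_i(-m)+g\sA_i(-m')$, and $g$ \emph{divides} $f$ if $f\in g\sA_i(m-m')$. Congruences are understood in the same way.

\subsubsection*{A partition of unity}
Set $z=tt^*$, so that $1-z=\eps\eps^*$. Any sequence of polynomials in $z$ of degree $O(\nu^9)$ lies in $\sA_0$. In particular,
\[
\omega_1=z^{\nu^8}\qquad\text{and}\qquad\omega_2=(1-z)^{\nu^8}
\]
are coprime elements of $\sA_0$. If $0\leq m=O(\nu^7)$, then $t^m$ and $(t^*)^m$ divide $\omega_1$, while $\eps^m$ and $(\eps^*)^m$ divide $\omega_2$.

Finally, let $\chi\in\sA_0$ be given by the polynomial in $z$ of degree $<2\nu^9$ that is congruent to $0$ modulo $z^{\nu^9}$ and to $1$ modulo $(1-z)^{\nu^9}$. Every fixed power of $\omega_1$ divides $\chi$, and every fixed power of $\omega_2$ divides $1-\chi$.

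\subsection{Admissible matrices}
\label{ss:admissible}
\begin{defn}
\label{defn:admissible}
Suppose $0\leq i\leq6$ and $e\geq1$ are integers, and $m=c\nu^7$ for a positive rational number $c$. A matrix $M\in\Mat_2(\sA_i[[x]])$ is \emph{admissible of level $i$ and type $(e,m)$} if $\det M=x^e$ and $M|_{x=0}=p\cdot(a,b)$, where
\begin{enumerate}
\item $p$ is a column of two coprime elements of $\sA_i(m)$, and $a,b\in\sA_i(-m)$ are coprime;
\item $a$ is coprime to $\omega_1\omega_2$; and
\item $b\equiv b_0^2\pmod a$ for some $b_0\in\sA_i(-m/2)$.
\end{enumerate}
\end{defn}

The first condition says that the constant term has rank exactly one. The third supplies a square root needed for doubling, and the second allows us to preserve the third.

\begin{lem}
\label{lem:normalform}
If $M$ is as in \textup{Definition~\ref{defn:admissible}}, then $M=\gamma\,\diag(1,x^e)\,\gamma'$, where $\gamma$ and $\gamma'$ have determinant $1$ and
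\begin{enumerate}
\item the columns of $\gamma$ have entries in $\sA_i(m)[[x]]$ and $\sA_i(-m)[[x]]$ respectively;
\item the first row of $\gamma'$ has entries in $\sA_i(-m)[[x]]$ and constant term $(a,b)$;
\item the second row of $\gamma'$ is $(a_0^2,b')$, where $b'\in\sA_i(m)$, and $a_0\in\sA_i(m/2)$ is coprime to $\omega_1\omega_2$.
\end{enumerate}
\end{lem}

\begin{proof}
By the Chinese remainder theorem, choose $a_0\in\sA_i(m/2)$ with
\[
a_0b_0\equiv\sqrt{-1}\pmod a,\qquad a_0\equiv\eps^{m/2}\pmod{\omega_1},\qquad a_0\equiv t^{m/2}\pmod{\omega_2}.
\]
Then $ab'-ba_0^2=1$ for some $b'\in\sA_i(m)$. Let $\gamma_1'$ be the matrix with rows $(a,b)$ and $(a_0^2,b')$. Complete $p$ to a matrix $\gamma_1$ of determinant $1$ whose second column has entries in $\sA_i(-m)$.

The matrix $\gamma_1^{-1}M\gamma_1'^{-1}$ is congruent to $E_{11}$ modulo $x$. It therefore equals
\[
(1+c_1E_{21})\diag(u,u^{-1})\diag(1,x^e)U(c_2),
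\]
where $u\in1+x\sA_i[[x]]$, $c_1\in x\sA_i(2m)[[x]]$ and $c_2\in x\sA_i(-2m)[[x]]$. Take $\gamma=\gamma_1(1+c_1E_{21})\diag(u,u^{-1})$ and $\gamma'=U(c_2)\gamma_1'$.
\end{proof}

\subsubsection*{Doubling}
The next construction is modeled on Ferrand's equations $(y_1,y_2^2)$ for a double structure \cite{Ferrand}.

\begin{lem}
\label{lem:doubling}
If $M$ is admissible of level $i$ and type $(e,m)$, then there is a column $\widehat F\in\sA_i[[x]]^2$ such that
\begin{enumerate}
\item $\widehat F\equiv x^eMe_1$ modulo $\sA_i(m/2)[[x]]$;
\item $x^{2e}$ lies in the ideal of $\sA_i[[x]]$ generated by the entries of $\widehat F$; and
\item for large $\nu$, the entries of $\widehat F|_{x=0}$ generate the unit ideal of $A$.
\end{enumerate}
\end{lem}

\begin{proof}
With the notation of Lemma~\ref{lem:normalform}, put $b''=\gamma'_{12}a_0\in\sA_i(-m/2)[[x]]$. Then $\gamma'_{11}b'-b''a_0=1$. Define
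\[
y_1=\gamma'_{11}x^e+b'',\qquad y_2=a_0x^e+b',\qquad \widehat F=\gamma\begin{pmatrix}y_1\\y_2^2\end{pmatrix}.
\]
The difference $\widehat F-x^eMe_1$ is $\gamma$ applied to the column with entries $b''$ and $2a_0b'x^e+b'^2$. These have coefficients in $\sA_i(-m/2)$ and $\sA_i(3m/2)$, which gives (1).

Next, $x^e=b'y_1-b''y_2$, so
\[
x^{2e}=(b'^2y_1-2b'b''y_2,\ \ b''^2)\,\gamma^{-1}\widehat F.
\]
The two entries of the row have coefficients in $\sA_i(m)$ and $\sA_i(-m)$. The two rows of $\gamma^{-1}$ have coefficients in $\sA_i(-m)$ and $\sA_i(m)$. This gives (2). Point (3) follows from the relation $\gamma'_{11}b'-b''a_0=1$.
\end{proof}

\subsection{The approximation theorem}
\label{ss:step}
\subsubsection*{A model family}
Fix integers $e,j\geq1$ and put $n=e+2j$. Factor $x^n-w^n=P_1(x,w)P_2(x,w)$, where $P_1$ and $P_2$ are homogeneous and monic in $x$, of degrees $j$ and $j+e$. Set
\[
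H(\alpha,\beta)=\begin{pmatrix}P_1(x,\alpha\beta)&\beta^n\\-\alpha^n&P_2(x,\alpha\beta)\end{pmatrix}.
\]
This family comes from the Kleinian singularity transverse to a stratum of a Schubert variety in the affine Grassmannian (cf.\ \cite{MOV}). We need only the following identities. We have $\det H=x^n$ and $H(0,0)=x^j\diag(1,x^e)$. With $\zeta=P_1(0,1)\in k^\times$,
\begin{equation}
\label{eqn:rankone}
H(\alpha,\beta)|_{x=0}=\begin{pmatrix}\zeta\beta^j\\-\alpha^{j+e}\end{pmatrix}\cdot(\alpha^j,\ \zeta^{-1}\beta^{j+e}).
\end{equation}
If $\alpha$ is invertible, then
\begin{equation}
\label{eqn:unipotent}
H(\alpha,\beta)=U(c_1)H(\alpha,0)U(c_2),\qquad c_1=\frac{x^j-P_1(x,\alpha\beta)}{\alpha^n},\quad c_2=\frac{x^{j+e}-P_2(x,\alpha\beta)}{\alpha^n}.
\end{equation}
Indeed, the two sides have the same diagonal, the same lower left entry and the same determinant.

\subsubsection*{A damped homotopy}
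We first treat a homotopy that has been multiplied by one member of our partition of unity.

\begin{prop}
\label{prop:step}
Suppose $i\in\{0,3\}$ and $M$ is admissible of level $i$ and type $(e,m)$. Let $\sigma$ be a path over a polynomial ring in $r$ variables, let $v\in\sA_i((x))^r$, and let $s_0\in\{\chi,1-\chi\}$. For every sufficiently large even integer $j$, there is an admissible matrix $M'$ of level $i+3$ and type $(e+2j,\,me/(e+2j))$ such that
\[
M'\equiv x^j\sigma(v,s_0)M \pmod{\sA_i(\nu^{i+1})[[x]]}.
\]
\end{prop}

\begin{proof}
By the symmetry between $t$ and $\eps$, we may assume $s_0=\chi$. We will define $M'$ by a formula with denominators and then show that they cancel. Put
\[
\fa(\lambda)=\sA_i(\lambda)[[x]][z^{-m}],\qquad \fb(\lambda)=\sA_i(\lambda)[[x]][\omega_1^{-1}],\qquad \fa=\fa(0).
\]
Then $\fa(\lambda)\subset\fb(\lambda)$, and $t^{-\lambda}=(t^*)^\lambda z^{-\lambda}\in\fa(-\lambda)$ for $0\leq\lambda=O(\nu^7)$. Moreover,
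\begin{equation}
\label{eqn:clear}
\omega_1\,\fa(\lambda)\subset\sA_i(\lambda)[[x]]\qquad\text{and}\qquad\chi\,\fb(\lambda)\subset\sA_i(\lambda)[[x]].
\end{equation}

\emph{Step 1: the homotopy.} Write $M=\gamma\Delta\gamma'$ as in Lemma~\ref{lem:normalform}, with $\Delta=\diag(1,x^e)$. The matrices
\[
g=\gamma\diag(t^{-m},t^m),\qquad g'=\diag(t^m,t^{-m})\gamma'
\]
lie in $SL_2(\fa)$, and $M=g\Delta g'$.

If $G$ is a matrix of indeterminates, then $G^{-1}\sigma(v,\det(G)s)G$ is a path over a polynomial ring. Apply Lemma~\ref{lem:nagata} to this path. In the resulting $Q$ and $h$, substitute $G=g$, the given $v$, and
\[
T=\tau x^{-l},\qquad\text{where }\tau=t^{\nu^{i+1}}.
\]
We keep $s$ as a variable, and write $\ell=he_1+e_2$. Choose the integer $l$ so large that $h$ and the entries of $Q\ell-e_2$ lie in $x\,\fa[\tau^{-1}][s]$. For $j$ large, $x^j\sigma(v,\chi)$ has entries in $\sA_i[[x]]$, and
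\begin{equation}
\label{eqn:Q}
x^j(Q-1)\in xs\Mat_2(\fa[s]),\qquad x^j\bigl(Q-g^{-1}\sigma(v,s)g\bigr)\in\tau s\Mat_2(\fa[s]).
\end{equation}

\emph{Step 2: the formula.} Put $n=e+2j$ and
\[
\alpha=t^{2m/n+\nu^{i+2}}\omega_1,\qquad\beta=(\eps^*)^{2m/n-\nu^{i+3}}\omega_2.
\]
The exponents are positive integers for large $\nu$. We also use
\[
\alpha_1=t^{-2m/n}\alpha=t^{\nu^{i+2}}\omega_1,\qquad\beta_1=t^{2m/n}\beta\in\sA_i(\nu^{i+3}).
\]
These satisfy $gH(\alpha_1,\beta_1)g'=\gamma H(\alpha,\beta)\gamma'$. Let $c_1,c_2$ be given by \eqref{eqn:unipotent} for $(\alpha_1,\beta_1)$. Their numerators are divisible by $\beta_1$, so they lie in $\fb(\nu^{i+3}-O(\nu^{i+2}))$. Define
\[
\Phi(s)=g\,U(c_1)\,Q\,U(h)\,H(\alpha_1,0)\,U(c_2-hx^e)\,g',\qquad M'=\Phi(\chi).
\]
Then $\det M'=x^n$.

\emph{Step 3: the estimate.} Since $Q|_{s=0}=1$, we have $\Phi(0)=gU(h)H(\alpha_1,\beta_1)U(-hx^e)g'$. Write
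\[
H(\alpha_1,\beta_1)=x^j\Delta+\beta_1^nE_{12}+\alpha_1H',
\]
where $H'$ has entries in $k[x,\alpha_1,\beta_1]$. Using $U(h)\Delta U(-hx^e)=\Delta$, we find
\[
\Phi(0)=x^jM+\beta^n\gamma E_{12}\gamma'+\alpha_1\,gU(h)H'U(-hx^e)g'.
\]
The second term has entries in $\sA_i(n\nu^{i+3})[[x]]$. The third has entries in $\omega_1\fa(\nu^{i+2}-O(\nu^{i+1}))$. By \eqref{eqn:clear},
\begin{equation}
\label{eqn:atzero}
\Phi(0)\equiv x^jM\pmod{\sA_i(\nu^{i+1})[[x]]}.
\end{equation}

Next, $\Phi(s)-\Phi(0)=g\,U(c_1)\,\Xi\,U(c_2-hx^e)\,g'$, where
\[
\Xi=(Q-1)U(h)H(\alpha_1,0)=x^j(Q-1)U(h)\Delta-\alpha_1^n\,(Q\ell-\ell)\cdot(1,0).
\]
The entries of $\Xi$ lie in $xs\,\fb(-O(\nu^{i+1}))[s]$. Every term of $\Phi(s)-\Phi(0)$ that involves $c_1$, $c_2$ or $\alpha_1^n$ has entries in $s\,\fb(\nu^{i+1})[s]$. The sum of the remaining terms is $g\,x^j(Q-1)\Delta\,g'$. By \eqref{eqn:Q}, we obtain
\[
\Phi(s)-\Phi(0)\equiv x^j(\sigma(v,s)-1)M\pmod{s\,\fb(\nu^{i+1})[s]}.
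\]
Now set $s=\chi$ and apply \eqref{eqn:clear} and \eqref{eqn:atzero}. This gives the required congruence, and shows in particular that $M'$ has entries in $\sA_i[[x]]$.

\emph{Step 4: admissibility.} Since $\Xi$ and $h$ are divisible by $x$, we have $M'\equiv\gamma H(\alpha,\beta)\gamma'\pmod x$. We now work at level $i+3$. There $\alpha\in\sA_{i+3}(2m/n)$ and $\beta\in\sA_{i+3}(-2m/n)$, and we have the divisibilities
\[
\omega_1\mid\alpha\mid\omega_1^2,\qquad\omega_2\mid\beta\mid\omega_2^2.
\]
In particular $\alpha$ and $\beta$ are coprime. By \eqref{eqn:rankone}, $M'|_{x=0}=\tilde p\cdot(\tilde a,\tilde b)$, where
\[
\tilde p=\gamma|_{x=0}\begin{pmatrix}\zeta\beta^j\\-\alpha^{j+e}\end{pmatrix},\qquad(\tilde a,\tilde b)=\alpha^j(a,b)+\zeta^{-1}\beta^{j+e}(a_0^2,b').
\]
These are coprime pairs in $\sA_{i+3}(me/n)$ and $\sA_{i+3}(-me/n)$ respectively.

The element $\tilde a$ is congruent to $\zeta^{-1}\beta^{j+e}a_0^2$ modulo $\omega_1$ and to $\alpha^ja$ modulo $\omega_2$. It is thus coprime to $\omega_1\omega_2$, and so to $\alpha$. Finally, $\tilde ab'-\tilde ba_0^2=\alpha^j$. Hence $a_0$ is invertible modulo $\tilde a$, and
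\[
\tilde b\equiv\bigl(\sqrt{-1}\,\alpha^{j/2}/a_0\bigr)^2\pmod{\tilde a}.\qedhere
\]
\end{proof}

\begin{thm}
\label{thm:approximation}
Suppose $M$ is admissible of level $0$, $\sigma$ is a path over a polynomial ring in $r$ variables, and $v\in\sA_0((x))^r$. There are arbitrarily large integers $j$ for which there is an admissible matrix $M''$ of level $6$ with
\[
M''\equiv x^j\sigma(v,1)M\pmod{\sA_0(\nu)[[x]]}.
\]
\end{thm}

\begin{proof}
The matrix $\sigma'(v,s)=\sigma(v,1)\sigma(v,1-s)^{-1}$ is again a path, and $\sigma(v,1)=\sigma'(v,1-\chi)\,\sigma(v,\chi)$. Apply Proposition~\ref{prop:step} to $M$, $\sigma$ and $\chi$, obtaining $M'$. Then apply it to $M'$, $\sigma'$ and $1-\chi$, with an exponent $j'$ so large that $x^{j'}\sigma'(v,1-\chi)$ has entries in $\sA_0[[x]]$. The result follows because $\sA_3(\nu^4)\subset\sA_0(\nu)$.
\end{proof}

\section{Applications to complete intersections}
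\label{s:applications}
We now prove the results stated in the introduction. Section~\ref{ss:local} treats the zero section of a rank $2$ vector bundle. Section~\ref{ss:global} passes from equations near a subvariety to global equations, and then removes the smoothness hypothesis.

\subsection{The zero section of a rank $2$ bundle}
\label{ss:local}
\begin{thm}
\label{thm:local}
Suppose $N$ is a rank $2$ vector bundle on a smooth affine scheme $Z$, and $c_2(N)\in CH^2(Z)$ is torsion. There are functions $F_1,F_2\in\OO(N)$ whose common zero locus contains the zero section as an open and closed subset.
\end{thm}

The proof occupies the rest of Section~\ref{ss:local}. We may assume that $Z$ is connected of dimension $d\geq1$.

\subsubsection*{A hypersurface and its formal neighborhood}
Write $S=\bigoplus_{j\geq0}S_j$ for the graded ring $\OO(N)$. Put $P=\operatorname{Proj}S$ and $\xi=c_1(\OO_P(1))$. The complement $N^\circ$ of the zero section is a ${\mathbf G}_m$-torsor over $P$ on which $\xi$ vanishes.

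Let $x\in S_d$ be a general element, and let $C\subset P$ be its zero scheme. Since $\operatorname{Sym}^dN^\vee$ has rank $d+1$, the form $x$ is non-zero on every fiber. Thus $C$ is finite and flat over $Z$, and in particular affine. By Bertini's theorem, $C$ is smooth and irreducible. The divisor $B=\{x=0\}\subset N^\circ$ is the spectrum of the smooth graded domain
\[
A=\bigoplus_{j\in\Z}H^0(C,\OO(j)).
\]

The subscheme $\{x^n=0\}\subset N^\circ$ has coordinate ring $\bigoplus_jH^0(nC,\OO(j))$. As $A$ is smooth, the projections from these rings to $A$ have compatible sections. We may choose them graded, by taking degree zero parts at each stage. We thereby identify these rings with $A[x]/x^n$, where $x$ has degree $d$. The map $S\to A[x]/x^n$ has kernel $x^nS$. It is surjective in degrees $j\geq nd$, because $H^1(P,\OO(j-nd))=0$ in that range. Consequently:
\begin{equation}
\label{eqn:lift}
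\text{if all coefficients of $f\in A[x]/x^n$ have order $\geq c\geq nd$, then $f$ lifts to $S_{\geq c}$.}
\end{equation}

\begin{lem}
\label{lem:pair}
The ring $A$ satisfies \textup{Hypothesis~\ref{hyp:pair}}.
\end{lem}

\begin{proof}
Let $\Theta$ and $\Theta'$ be the two tautological line bundles on $Y_0=C\times J_1\times J_1$. Apply Lemma~\ref{lem:bounded} to $\kappa=c_1(\Theta)^2-\xi\,c_1(\Theta')$ to obtain $Y\to Y_0$. On $Y\times_CB$, the class $c_1(\Theta)^2$ is torsion. By Proposition~\ref{prop:twosections} there are an integer $q>0$, sections $t,\eps$ of $\Theta^q$, and sections $t^*,\eps^*$ of $\Theta^{-q}$ on $Y\times_CB$ with $tt^*+\eps\eps^*=1$. Each is a finite sum of homogeneous components, and the component of degree $j$ is a section of $\Theta^{\pm q}(j)$ on $Y$.

For large $\nu$, the number $D/q$ is an integer. The pair of line bundles $(\OO(D/q),\OO(D^2/q^2))$ defines a section $C\to Y_0$ that kills $\kappa$, and this section lifts to $Y$. Under pullback, sections of $\Theta^{\pm q}(j)$ become elements of $A_{j\pm D}$. This gives the required estimates. A general change of basis over $k$ makes all four elements non-zero.
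\end{proof}

We may therefore use the notation and results of Section~\ref{s:approximation}.

\subsubsection*{Matrices with bounded poles and large residue}
\begin{prop}
\label{prop:family}
There exist a sequence $G_\nu\in SL_2(S[1/x])$ whose denominators divide a fixed power of $x$, an integer $r\geq1$, an admissible matrix $M$ of level $0$, a path $\sigma$ over a polynomial ring, and a vector $v$ with entries in $\sA_0((x))$, such that
\[
x^rG_\nu=\sigma(v,1)\,M\qquad\text{in }\Mat_2(\sA_0((x))).
\]
\end{prop}

\begin{proof}
We prove one identity over a parameter space of finite type and then specialize it.

\emph{Step 1: the parameter space.} Let $Y_0$ be the Weil restriction of $C\times J_1$ along $C\to Z$. It is smooth and affine over $Z$ \cite[\S7.6]{BLR}. We indicate base change over $Z$ by subscripts. There is a universal line bundle $\Theta$ on $C_{Y_0}$; put $\theta=c_1(\Theta)$. By the projective bundle formula, the pushforward of $\theta$ to $P_{Y_0}$ is $\kappa+\xi\kappa'$, with $\kappa\in CH^2(Y_0)$ and $\kappa'\in CH^1(Y_0)$. Let $Y\to Y_0$ be given by Lemma~\ref{lem:bounded} for $\kappa$.

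Put $m=\nu^7$, and choose a section $Z\to Y_0$ along which $\Theta$ becomes $\OO(mD)$. The class $\kappa+\xi\kappa'$ pulls back to
\[
dmD\,\xi^2=-dmD\,(c_2(N)+\xi\,c_1(N)).
\]
Since $c_2(N)$ is torsion, $\kappa$ pulls back to zero for large $\nu$. Our section thus lifts to a section $\rho_\nu:Z\to Y$.

\emph{Step 2: a universal matrix.} Consider the localization sequence
\[
H^{3,2}(N_Y^\circ\setminus B_Y,\Q)\stackrel{\partial}{\longrightarrow}CH^1(B_Y)_\Q\longrightarrow CH^2(N^\circ_Y)_\Q.
\]
The class $\theta$ maps to $\kappa$, which is zero in the last group. The scheme $N^\circ_Y\setminus B_Y$ is affine. By Proposition~\ref{prop:gamma}(1) and Theorem~\ref{thm:known}(1), there is a matrix $G\in SL_2(\OO(N_Y)[1/x])$ such that $\partial\cl(G)$ is a positive integer multiple of $\theta$.

\emph{Step 3: comparison with a diagonal matrix.} As above, choose a graded identification of the completed coordinate ring of $N_Y^\circ$ along $B_Y$ with $\widehat R=\OO(B_Y)[[x]]$. By Popescu's theorem \cite{Popescu}, $\widehat R$ is a filtered colimit of smooth $\OO(B_Y)[x]$-algebras. Hence $\Spec\widehat R\to N^\circ_Y$ factors through an affine scheme $V$ that is smooth over $B_Y\times\aone$. We may assume that $V\to N_Y^\circ$ preserves $x$, and that on $\{x=0\}$ it agrees with the projection to $B_Y$. We pull $G$ back to $V[1/x]$ along the map to $N^\circ_Y$, and $\Theta$ back to $V$ along the projection.

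Let $V'\to V$ be the scheme of isomorphisms $\gamma':\OO^2\to\Theta^{-1}\oplus\Theta$ of determinant $1$. It is smooth and affine. Put
\[
G_1=\gamma'^{-1}\diag(x^{-1},x)\,\gamma'\in SL_2(\OO(V')[1/x]).
\]
The class of $G_1$ in $K_1$ is $([\Theta]-[\Theta^{-1}])\cdot\{x\}$. Up to sign, $\cl$ is the weight $2$ part of the Chern character. Thus $\cl(G_1)=\pm2\theta\cup[x]$, which has residue $\pm2\theta$.

After replacing $G$ by $G^{\pm2}$, we can find $r\geq1$ such that $\cl(G)-\cl(G_1^r)$ has residue zero. This class therefore extends to $V'$. Apply both parts of Proposition~\ref{prop:gamma}. After replacing $G$ and $G_1^r$ by a common power, we find $\gamma_0\in SL_2(\OO(V'))$ such that $G=\gamma_0G_1^r$ in $\Gamma(V'[1/x])$. By Theorem~\ref{thm:known}(1), $G(\gamma_0G_1^r)^{-1}$ is the endpoint of a path, and this path is induced by Lemma~\ref{lem:induced}. We obtain
\begin{equation}
\label{eqn:universal}
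x^rG=\sigma(v,1)\,\gamma_0\,\gamma'^{-1}\diag(1,x^{2r})\,\gamma',
\end{equation}
where $v$ has entries in $\OO(V')[1/x]$.

\emph{Step 4: specialization.} The sections $\rho_\nu$ induce homomorphisms $\widehat R\to A[[x]]$ that are graded modulo each power of $x$. Modulo $x^n$, a fixed element of $\widehat R$ has finitely many homogeneous components. We thus obtain a homomorphism $\OO(V)\to\sA_0[[x]]$.

The pullback of $\Theta$ to $A[x]/x^n$ is a graded invertible module. Its reduction modulo $x$ is $\bigoplus_jH^0(C,\OO(mD+j))$, which has a homogeneous basis element of degree $-mD$. Lift this element to compatible homogeneous bases for all $n$. In the resulting trivialization, each fixed section of $\Theta^{\pm1}$ on $V$ specializes to an element of $\sA_0(\pm m)[[x]]$.

Put $a=\omega_1(t^*)^m+\omega_2(\eps^*)^m\in\sA_0(-m)$. This element is coprime to $\omega_1\omega_2$, and hence to $t^m$. Choose $b\in\sA_0(-m)$ and $b'\in\sA_0(m)$ with $ab'-bt^m=1$, and specialize $\gamma'$ to the matrix with rows $(a,b)$ and $(t^m,b')$. The $\OO(V)$-algebra $\OO(V')$ is generated by the pairings of the two rows of $\gamma'$ with sections of $\Theta$ and $\Theta^{-1}$ respectively. So we obtain a homomorphism $\OO(V')\to\sA_0[[x]]$.

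Since $b\equiv(\sqrt{-1}/t^{m/2})^2\pmod a$, the specialization $M$ of $\gamma_0\gamma'^{-1}\diag(1,x^{2r})\gamma'$ is admissible of level $0$ and type $(2r,m)$. Take $G_\nu=\rho_\nu^*G$. The specialization of \eqref{eqn:universal} is the required identity.
\end{proof}

\subsubsection*{The equations}
\begin{proof}[Proof of Theorem~\ref{thm:local}]
By Proposition~\ref{prop:family} and Theorem~\ref{thm:approximation}, there is an admissible matrix $M''$ of level $6$ that is congruent, modulo $\sA_0(\nu)[[x]]$, to a sequence of matrices $x^jG_\nu\in\Mat_2(S)$. Let $(e,m)$ now denote the type of $M''$. Let $\widehat F$ be given by Lemma~\ref{lem:doubling}, and put $n=2e+1$. From now on $\nu$ is large.

By \eqref{eqn:lift}, there is a matrix $\widetilde M\in\Mat_2(S)$ congruent to $M''$ modulo $x^n$. Its determinant is $x^e(1+xf)$ for some $f\in S$. By Lemma~\ref{lem:doubling}(1) and \eqref{eqn:lift}, there is a column $F\in S^2$, with entries $F_1$ and $F_2$, such that
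\[
F\equiv\widehat F\pmod{x^n}\qquad\text{and}\qquad F\equiv x^e\widetilde Me_1\pmod{S_{\geq mD/4}}.
\]
In particular $F$ vanishes on the zero section. Multiplying the second congruence by the adjugate of $\widetilde M$ gives
\begin{equation}
\label{eqn:first}
x^{2e}(1+xf)\in(F_1,F_2)+S_{\geq mD/4}.
\end{equation}
On the other hand, multiply the relation of Lemma~\ref{lem:doubling}(2) by an element of $S$ of high degree, and lift its coefficients by \eqref{eqn:lift}. This shows that there is an integer $q=O(\nu^6D)$ with
\begin{equation}
\label{eqn:second}
S_q\cdot x^{2e}\subset(F_1,F_2,x^{2e+1}).
\end{equation}
As $m$ is a positive constant times $\nu^7$, we may fix $\nu$ so large that $mD/4>2eq$.

Suppose the zero section is not open in $\{F=0\}$. Then there is a homomorphism $\varphi:S\to k[[\pi]]$ that kills $F_1$ and $F_2$, and such that the least valuation $\mu$ of an element of $\varphi(S_1)$ is positive and finite. The least valuation of an element of $\varphi(S_l)$ is then $l\mu$.

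If $\varphi(x)=0$, then $\varphi$ defines a $k((\pi))$-point of $B$ at which $\widehat F|_{x=0}$ vanishes. This contradicts Lemma~\ref{lem:doubling}(3). Otherwise $\varphi(x)$ has a finite positive valuation $\lambda$. Then \eqref{eqn:first} gives $2e\lambda\geq\mu mD/4$, while \eqref{eqn:second} gives $\lambda\leq\mu q$. This contradicts the choice of $\nu$.
\end{proof}

\subsection{From local to global equations}
\label{ss:global}
\begin{thm}
\label{thm:global}
Suppose $X$ is a smooth affine variety and $Z\subset X$ is a local complete intersection of pure codimension $2$. If $[Z]\in CH^2(X)$ is torsion, then the support of $Z$ is the common zero locus of two regular functions. If $Z$ is irreducible, the converse holds as well.
\end{thm}

\begin{proof}
For the converse, a complete intersection with support $Z$ has class zero, and this class is a positive multiple of $[Z_{\mathrm{red}}]$. We prove the first assertion in two steps.

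\emph{Step 1: $Z$ is smooth.} Let $N$ be the normal bundle. By the self-intersection formula, $c_2(N)$ is torsion. Since $Z$ is smooth and affine, its formal neighborhoods in $X$ and in $N$ are isomorphic. Theorem~\ref{thm:local} therefore gives an ideal $I\subset\OO(X)$ with zero locus $Z$ such that $I/I^2$ has two generators. By Nakayama's lemma, $I=(f,g)$ on an affine open neighborhood $X_1$ of $Z$. Raising $F_1$ to a suitable power on each component of $Z$, we may assume that the cycle of $V(I)$ is a multiple of $[Z]$.

Put $X_2=X\setminus Z$ and $X_{12}=X_1\cap X_2$. The morphism $(f,g):X_{12}\to\A^2\setminus0$ defines an element $u\in\Gamma(X_{12})$. The Mayer--Vietoris boundary of $\cl(u)$ in $CH^2(X)_\Q$ is $\pm[V(I)]=0$. Hence $\cl(u)$ is a sum of classes restricted from $X_1$ and $X_2$. By Proposition~\ref{prop:gamma}, some power $u^l$ is a product $u_1u_2$ with $u_i\in\Gamma(X_i)$. The pair $(f^l,g)$ represents $u^l$. Replacing $f$ by $f^l$, and $I$ accordingly, we may assume that $u=u_1u_2$.

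We now use Serre's construction. On $X_{12}$ there is the Koszul extension $0\to\OO\to\OO^2\to\OO\to0$, whose first map is $(f,g)$. Since $X$ and $X_1$ are affine, $H^1(X_2,\OO)\cong H^2_Z(X,\OO)\cong H^1(X_{12},\OO)$. So this extension is the restriction of an extension of $\OO$ by $\OO$ on $X_2$. Glue the latter to $\OO^2$ on $X_1$. We obtain a rank $2$ bundle $E$ on $X$ with trivialized determinant, and a section of $E$ with zero scheme $V(I)$.

The classifying map $X\to BSL_2$ of $E$ is trivial on $X_1$. On $X_2$ it factors through $B{\mathbf G}_a$, which is $\aone$-contractible. Its clutching class is the map $(f,g):X_{12}\to SL_2/{\mathbf G}_a=\A^2\setminus0$, that is, $u$. Since $u=u_1u_2$, the classifying map is null-homotopic. By Theorem~\ref{thm:known}(1), $E$ is trivial. Thus $I$ is generated by two elements.

\emph{Step 2: the general case.} The ideal of $Z$ has a resolution by projective modules $\phi:P_1\to P_0$ of ranks $r$ and $r+1$. Let $X'$ be the open subscheme of the total space of $\mathcal Hom(P_1,P_0)$ where the tautological map has rank $\geq r-1$. Let $Z'\subset X'$ be the locus where the rank is exactly $r-1$; it is smooth of codimension $2$.

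The ideal of $Z$ is locally generated by two elements, so $\phi$ defines a section $X\to X'$. By the Hilbert--Burch theorem, $\phi^{-1}(Z')=Z$ as schemes, and hence $\phi^*[Z']=[Z]$. The complement of $X'$ in the total space has codimension at least $6$, so $\phi^*:CH^2(X')\to CH^2(X)$ is an isomorphism. Therefore $[Z']$ is torsion.

Choose a torsor $X''\to X'$ under a vector bundle, with $X''$ affine. As $X$ is affine, $\phi$ lifts to $X''$. By Step 1, the inverse image of $Z'$ in $X''$ is the common zero locus of two functions. Their pullbacks to $X$ cut out $Z$.
\end{proof}

Since $CH^2(\A^n)=0$, we obtain Theorem~\ref{thmintro:murthy}.

\begin{cor}
\label{cor:murthy}
Every local complete intersection of pure codimension $2$ in $\A^n_k$ is a set-theoretic complete intersection. \qed
\end{cor}

\subsubsection*{Higher codimension}
Theorem~\ref{thm:local} can be iterated to give the following partial result in arbitrary codimension.

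\begin{cor}
\label{cor:split}
Suppose $Z\subset\A^n_k$ is a smooth closed subvariety whose normal bundle is a direct sum of line bundles and a rank $2$ bundle with torsion second Chern class. Then $Z$ is a set-theoretic complete intersection. In particular, the conclusion holds if there is a chain of smooth closed subvarieties $Z=Z_c\subset\cdots\subset Z_0=\A^n$, each of codimension $1$ in the next.
\end{cor}

\begin{proof}
For vector bundles on $Z$, write $N\rightsquigarrow N'$ if there is a morphism of $Z$-schemes $N\to N'$ such that the zero section of $N$ is an open and closed subset of the inverse image of that of $N'$. This relation is transitive and compatible with direct sums. By Theorem~\ref{thm:local}, $N\rightsquigarrow\OO^2$ whenever $N$ has rank $2$ and $c_2(N)$ is torsion. This applies in particular to $N=\OO\oplus L$ for any line bundle $L$. By induction, the normal bundle $N_Z$ satisfies $N_Z\rightsquigarrow\OO^c$, where $c$ is the codimension.

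It follows that $Z$ is the support of a local complete intersection with trivial conormal bundle. Any such subscheme of $\A^n$ is a set-theoretic complete intersection by Boraty\'nski's theorem \cite{Bor78}. In the last statement, $N_Z$ is a sum of line bundles, one of which is trivial because $Z_1$ is a hypersurface in $\A^n$.
\end{proof}

\end{document}
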